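# The sampling threshold for geodesic wave propagation on data graphs, and a Boltzmann limit at the threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Sample $N$ points from a closed $n$-manifold, form a graph Laplacian $L_N$, and evolve a wave packet of wavelength $h$ by $e^{-it\sqrt{L_N}}$. We prove that the packet follows a geodesic as soon as $Nh^{n+1}\to\infty$. When $Nh^{n+1}$ tends to a positive constant, its intensity is governed instead by an explicit linear Boltzmann equation. The exponent $n+1$ is therefore sharp for every standard normalization but one. For the diffusion-maps normalization the scattering cancels, and polynomially fewer samples suffice.

## 1. Results

Let $M\subset\mathbb R^d$ be a smooth closed connected submanifold of dimension $n\ge2$. Let $x_1,\dots,x_N$ be i.i.d. with law $\mu=p\,dx$, where $p$ is smooth and positive. Let $\kappa\ge0$ be smooth and vanish on $[1,\infty)$, with $\kappa(0)>0$ and $\int_{\mathbb R^n}\kappa(|y|^2)dy=1$. Put $c_2=\int\kappa(|y|^2)y_1^2\,dy$. For a bandwidth $r$ and a fixed $\lambda\ge0$, define
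$$k_r(x,y)=r^{-n}\kappa\Big(\frac{|x-y|^2}{r^2}\Big),\qquad q_i=\frac1N\sum_jk_r(x_i,x_j),\qquad w_{ij}=\frac{k_r(x_i,x_j)}{N^2(q_iq_j)^\lambda},$$
$$m_i=\sum_jw_{ij},\qquad (L_Nu)_i=\frac2{c_2r^2m_i}\sum_jw_{ij}(u_i-u_j).$$
The case $\lambda=0$ is the random-walk Laplacian, and $\lambda=1$ is the diffusion-maps Laplacian of [CL].

Call a sequence *negligible* if it is $O((\log N)^{-k})$ for every $k$. We assume throughout that
$$h\le N^{-c}\ \text{ for some }c>0,\qquad \epsilon:=\frac rh+\Big(\frac{\log^4N}{Nr^n}\Big)^{\frac1{n+2}}\ \text{ is negligible}.$$
Up to subpolynomial factors, this allows every bandwidth between the connectivity scale $N^{-1/n}$ and the wavelength.

Fix $(x_0,\xi_0)\in S^*M$. A coherent state is a multiple $\psi$ of $e^{i\varphi/h}$, where $\varphi$ is smooth, $\varphi(x_0)=0$, $d\varphi(x_0)=\xi_0$ and $\operatorname{Im}\varphi\ge c\operatorname{dist}(\cdot,x_0)^2$. The graph wave and its intensity are
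$$u(t)=e^{-it\sqrt{L_N}}(\psi(x_i))_{i\le N},\qquad \nu^N_t=\frac{\sum_im_i|u_i(t)|^2\delta_{x_i}}{\sum_im_i|u_i(t)|^2}.$$

Let $\mathsf H$ be the geodesic vector field on $S^*M$. For $\beta\ge0$ set
$$\mathcal Cb(x,\xi)=\frac{\beta(1-\lambda)^2}{(2\pi)^{n-1}p(x)}\int_{S_x^*M}(1-\xi\cdot\xi')^2\,b(x,\xi')\,d\xi',\qquad \gamma=\mathcal C1,\qquad\mathcal G=\mathsf H+\mathcal C-\gamma .$$
The Boltzmann operator $\mathcal G$ generates a random flight, which follows geodesics and changes direction at rate $\gamma$.

Let $\ell_*$ be the supremum of those $\ell$ for which, at every $x$, the initial directions of geodesic loops of length at most $\ell$ form a null set in $S^*_xM$. Always $\ell_*\ge2\operatorname{inj}(M)$. We have $\ell_*=\infty$ for manifolds without conjugate points, and for generic metrics [SZ].

**Theorem 1.** Suppose $\beta_N:=1/(Nh^{n+1})\to\beta\in[0,\infty)$. Let $t_1<\infty$. If $(1-\lambda)\beta\neq0$, assume also $t_1\le\ell_*/2$. Then for every $a\in C(M)$,
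$$\sup_{0\le t\le t_1}\Big|\int a\,d\nu_t^N-(e^{t\mathcal G}a)(x_0,\xi_0)\Big|\longrightarrow0\quad\text{in probability.}$$

**Corollary 2 (sharp threshold).** Let $\lambda\ne1$, $0<t<\operatorname{inj}(M)$ and $\inf_N Nh^{n+1}>0$. Then $\nu^N_t\to\delta_{\exp_{x_0}(t\xi_0)}$ in probability if and only if $Nh^{n+1}\to\infty$.

Indeed, a broken geodesic of length $t$ ends at distance less than $t$ from $x_0$. So along a subsequence with $\beta_N\to\beta>0$, the limit gives the geodesic endpoint mass exactly $\exp(-\int_0^t\gamma)<1$, with the integral taken along the geodesic.

**Theorem 3 (diffusion maps).** Let $\lambda=1$ and suppose that $\epsilon^2\beta_N$ is negligible. Then the conclusion of Theorem 1 holds with $\mathcal G=\mathsf H$, for every $t_1$. In particular, with $r=h(Nh^n)^{-1/(2n+2)}$ it holds whenever $N\ge h^{-\alpha}$ for some $\alpha>n+1-\frac1{n+2}$.

Thus $\lambda=1$ is strictly better even for uniform $p$, where all normalizations have the same continuum limit.

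### Previous work

Kumar [K] proved the quantum–classical correspondence for $L_N$, which underlies the algorithms of [KS]. His theorem gives error $O(h)$ for times below the injectivity radius. It requires $r\le h^{3/2}$ and $N\gg h^{-(19n/2+16)}$. The best exponent among his variants is $11n/2+8$. On a surface these conditions read $h^{-35}$ and $h^{-19}$, against $h^{-3}$ here.

For individual eigenpairs there are convergence rates, optimal rates and central limit theorems [GGHS, AV, GLV, LGLS]. These compare the graph with its continuum limit. At our threshold, dispersion and homogenization are expected to shift phases by $h^{-1}((r/h)^2+(Nr^n)^{-1})\gg1$, so we compare with a renormalized operator instead.

Rayleigh scattering in Euclidean random matrices was predicted in physics [GS]. Rigorous Boltzmann limits are known for weak disorder on $\mathbb R^n$ and on lattices [EY, LS]. I know of no earlier kinetic limit for a random geometric graph or on a curved closed manifold.

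We give no convergence rate, we do not treat $\beta_N\to\infty$ for $\lambda\ne1$, and we do not claim that the exponent in Theorem 3 is sharp.

### Method

Section 3 computes the effect of one sample point on a regularized resolvent. Section 4 shows that the mean of this resolvent is pseudodifferential, by moving the sample along $\mu$-preserving flows. Section 5 replaces the graph by a pseudodifferential operator plus independent scatterers, and Section 6 solves that model.

Section 6 uses the idea of Black, Drogin and Hernández [BDH] of closing self-consistent equations with $L^4$ bounds. Randomized spectral cluster bounds related to Lemma 9 appear in [CMS]. The comparison of a graph with step functions follows [GGHS].

## 2. Notation and tools

We write $A\lessapprox B$, or $A=\tilde O(B)$, if $|A|\le(\log N)^CB$. The letter $\mathfrak n$ denotes any deterministic negligible quantity. "W.o.p." means with probability $1-O(N^{-\infty})$. Every random quantity whose expectation we take is bounded by a power of $N$, so w.o.p. bounds may be used inside expectations.

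Put $\rho=p^{2-2\lambda}$ and $\mathcal H=L^2(\rho\,dx)$, with inner product $\langle\cdot,\cdot\rangle$ and bilinear pairing $(\cdot,\cdot)$. Let $\mathcal H_N=\ell^2(m)$. Define the self-adjoint operators
$$P=-h^2\rho^{-1}\operatorname{div}(\rho\nabla),\qquad P_N=h^2L_N.$$

Let $\Psi_c$ be the class of semiclassical pseudodifferential operators of order zero microlocalized in a fixed compact set, and let $\Psi=\mathbb C+\Psi_c$. Fix a quantization $\operatorname{Op}$ that takes real symbols to self-adjoint operators. From [Z] we use the symbolic and functional calculi, Egorov's theorem, the short-time parametrix and Beals's theorem. Their constants depend on finitely many seminorms.

For $o\in M$ put
$$\omega_o=(1+\operatorname{dist}(o,\cdot)/h)^{-n},\qquad f^\sharp(o)=h^{-n/2}\|\omega_of\|.$$
Kernels in $\Psi_c$, and their $h\nabla$-derivatives, are $O(h^{-n}(1+\operatorname{dist}/h)^{-\infty})$. Hence $\omega_o|(h\nabla)^jCf|\lesssim f^\sharp(o)$ for $C\in\Psi_c$, and $(Cf)^\sharp\lesssim f^\sharp$ for $C\in\Psi$. Also $\omega_of^\sharp\le f^\sharp(o)$, and Young's inequality gives
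$$\|f^\sharp\|_{L^q}\lesssim\min\big(\|f\|_{L^q},\,h^{-n(1/2-1/q)}\|f\|\big),\qquad q\ge2.\tag{1}$$

We use two further results.

**Quasimode bounds [KTZ].** Suppose $\mathcal P\in\Psi$ has a real principal symbol whose fibrewise zero sets are regular and have positive definite second fundamental form. For compactly microlocalized $f$,
$$\|f\|_{L^q}\lesssim h^{-\sigma_q}(\|f\|+h^{-1}\|\mathcal Pf\|),$$
where $\sigma_\infty=\frac{n-1}2$, and $\sigma_q=1/q$ at $q=\frac{2(n+1)}{n-1}$. Interpolation gives $\sigma_4\le\frac{n-1}4-\frac18$.

**Matrix Efron–Stein inequality [PMT, Theorem 4.2].** Let $\Xi$ be a centred Hermitian matrix function of independent variables, and let $\Xi^i$ be obtained by resampling the $i$th variable. Put $\mathbf V=\frac12\sum_i\mathbb E'(\Xi-\Xi^i)^2$, where $\mathbb E'$ averages over the resampled variable. For every integer $k\geq1$,
$$\mathbb E\operatorname{tr}\Xi^{2k}\le(4k)^k\,\mathbb E\operatorname{tr}\mathbf V^k.$$

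## 3. The effect of one sample point

Fix $\chi\in C_c^\infty(\mathbb R,[0,1])$ equal to $1$ on $[0,2]$. Let $J$ be restriction to the sample, and let $S=J\chi(P):\mathcal H\to\mathcal H_N$. For $|z-1|\le\frac12$ set
$$Q=P_N-z+2SS^*,\qquad F=S^*Q^{-1}S,\qquad T=h^{-1}(1-2F).$$
The term $2SS^*$ removes the resonance at $z$. The true resolvent is recovered from the identity
$$(P_N-z)Q^{-1}S=hST.\tag{2}$$
The continuum counterparts are
$$Q_0=P-z+2\chi(P)^2,\qquad g_z(y)=\frac{\chi(y)}{y-z+2\chi(y)^2},\qquad\tau_z=1-2\chi g_z=\frac{y-z}{y-z+2\chi^2}.$$
The denominator has real part at least $\frac12$ for $y\ge0$.

### 3.1 A Lipschitz estimate

Write $\nabla_ru(x,y)=\frac hr(u(x)-u(y))$ when $\operatorname{dist}(x,y)\le3r$. Define $P_r$ and $Q_r$ by
$$(P_ru,\phi)=c_2^{-1}\iint k_r(x,y)\sqrt{\rho(x)\rho(y)}\,\nabla_ru\,\nabla_r\phi\,dx\,dy,\qquad Q_r=P_r-z+2\chi(P)^2 .$$
Taylor expansion in normal coordinates gives
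$$|(P_r-P)f|(x)\lesssim\frac rh\sup_{B(x,2r)}\sum_{j\le3}|h^j\nabla^jf|.\tag{3}$$
For a base point $o$, with $\omega=\omega_o$, define
$$\|u\|_0=\|\omega u\|_{L^\infty},\qquad\|u\|_1=\|u\|_0+\|\omega(x)\nabla_ru(x,y)\|_{L^\infty},$$
$$\|\phi\|_*=\int\frac{|\phi|}{\omega}+r^{-n}\iint_{\operatorname{dist}\le3r}\frac{|\nabla_r\phi|}{\omega(x)},\qquad\|f\|_{-1}=\sup_{\|\phi\|_*\le1}|(f,\phi)|.$$
All estimates in this section are uniform in $o$ and $z$.

**Lemma 4.** For bounded $u$, $\ \|u\|_1\lessapprox\|Q_ru\|_{-1}$.

*Proof. Step 1.* The flat version $P_\flat$ of $P_r$ has multiplier $(h/r)^2l(r\xi)$, where
$$l(\xi)=\frac2{c_2}\int\kappa(|y|^2)(1-\cos y\cdot\xi)\,dy.$$
The function $l$ is a constant minus a Schwartz function, and $l\asymp\min(|\xi|^2,1)$. For $|v|,|v'|\le4r$ consider
$$\frac{(h/r)(1-e^{-iv\cdot\xi})}{(h/r)^2l(r\xi)+1}\qquad\text{and}\qquad\frac{(h/r)^2(1-e^{-iv\cdot\xi})(1-e^{-iv'\cdot\xi})}{(h/r)^2l(r\xi)+1}.$$
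On $|\xi|\lesssim1/h$, and on each dyadic shell between $1/h$ and $1/r$, these are bounded together with all rescaled derivatives. On $|\xi|\gtrsim1/r$ each is a trigonometric polynomial times the sum of a constant and a Schwartz function of $r\xi$. So both are Fourier transforms of measures whose total variation, weighted by $(1+|y|/h)^k$, is $O_k(\log N)$.

Let $x,x'$ be Lebesgue points of $u$ within distance $3r$. Use normal coordinates at $x$, in which $x'=v$. Let $\varsigma$ be the uniform probability density on a small ball about $0$, and put
$$\phi=(P_\flat+1)^{-1}\tfrac hr(\varsigma-\varsigma(\cdot-v)).$$
Multiply $\phi$ by a fixed cutoff in the chart. This changes $(P_\flat+1)\phi$ by $O(h^\infty)$ in $L^1$. The multiplier bounds give $\omega(x)\|\phi\|_*\lesssim\log N$.

The kernel of the form of $P_r$ differs from $\rho(x)$ times the flat kernel by $O((|y|+r)r^{-n})$. Pairing with $u$ and shrinking the ball, we get
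$$\omega(x)|\nabla_ru(x,x')|\lesssim\log N\,(\|P_ru\|_{-1}+\|u\|_0+h\|u\|_1).$$
Since $\|(P_r-Q_r)u\|_{-1}\lesssim\|u\|_0$, it follows that
$$\|u\|_1\lesssim\log N\,(\|Q_ru\|_{-1}+\|u\|_0).\tag{4}$$

*Step 2.* Let $s=(\log N)^{-2}$. The operator $\chi(s^2P)$ fixes constants, and its kernel decays rapidly at scale $sh\ge r$. Chaining steps of length $r$ gives $\|u-\chi(s^2P)u\|_0\lesssim s\|u\|_1$.

Now let $\phi$ be the kernel of $\chi(s^2P)Q_0^{-1}$ with one variable frozen at $x$. It satisfies the kernel bounds of Section 2 with constants $s^{-C}$. Moreover
$$\chi(s^2P)u(x)=(Q_ru,\phi)+(u,(P-P_r)\phi).$$
By (3),
$$\|u\|_0\lesssim s\|u\|_1+s^{-C}\Big(\|Q_ru\|_{-1}+\frac rh\|u\|_0\Big).$$
Absorb the last term, then use (4) to absorb the first. ∎

### 3.2 Transfer to the graph

Partition $M$ into the Voronoi cells $U$ of a maximal $\epsilon r/2$-separated set. Call a configuration of $N$ or $N-1$ points *good* if each $U$ contains $(1\pm\epsilon)N\mu(U)$ of them. In both cases we keep the factor $N$ in all definitions.

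Let $\mathcal E_N$ be the event that the sample satisfies this condition with $\epsilon/2$. Chernoff's bound gives $\mathbb P(\mathcal E_N^c)\le e^{-c\log^4N}$. On $\mathcal E_N$, the configuration stays good when any one point is moved or deleted.

For a good configuration, divide each $U$ into parts of equal $\mu$-measure, one for each of its points. This gives cells $U_i\subset B(x_i,\epsilon r)$ with $\mu(U_i)=(1+O(\epsilon))/N$. Comparing sums with integrals, we obtain for $x\in U_i$ and $y\in U_j$
$$q_i=p(x)+O(\epsilon),\qquad\frac{m_i}{|U_i|}=\rho(x)+O(\epsilon),$$
$$\frac{w_{ij}}{|U_i||U_j|}=k_r(x,y)\sqrt{\rho(x)\rho(y)}+O(\epsilon r^{-n})1_{\operatorname{dist}(x,y)\le2r}.\tag{5}$$
In the same way $N^{-1}\sum_if^\sharp(x_i)^2\lesssim\|f\|^2$, and for $C\in\Psi_c$ and smooth $a$,
$$\langle JCf,aJCf\rangle_{\mathcal H_N}=\langle Cf,aCf\rangle+O(\epsilon)\|f\|^2.\tag{6}$$

Regard $u\in\mathcal H_N$ as a step function on the cells. Let $\mathbf m=\operatorname{diag}(m_i)$ and $\mathbf Q=\mathbf mQ$. Let $\phi_i$ be the $dx$-average of $\phi$ over $U_i$. For a vector $c$, put $\|c\|_{-1}=\sup_{\|\phi\|_*\le1}|\sum c_i\phi_i|$.

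**Lemma 5.** For a good configuration, $Q$ is invertible and
$$\|u\|_1\lessapprox\|\mathbf Qu\|_{-1},\qquad\|Q^{-1}Sf-Jg_z(P)f\|_1\lessapprox\epsilon f^\sharp(o),\qquad|(hT-\tau_z(P))f|\lessapprox\epsilon f^\sharp .$$
In particular, $Q^{-1}S-Jg_z(P)$ and $hT-\tau_z(P)$ have operator norm $\tilde O(\epsilon)$.

*Proof.* The sum $\sum_i(\mathbf Qu)_i\phi_i$ is the form $(Q_ru,\phi)$ with each kernel replaced by its step-function version. By (5), the two differ by $O(\epsilon)\|u\|_1\|\phi\|_*$. Lemma 4 then gives the first bound, and hence invertibility.

Let $u=Q^{-1}Sf$. The first bound gives $\|u\|_1\lessapprox f^\sharp(o)$, so $\|Q_ru-\chi(P)f\|_{-1}\lessapprox\epsilon f^\sharp(o)$. By (3), the function $\tilde f=g_z(P)f$ satisfies the same inequality. Apply Lemma 4 to $u-\tilde f$, and note that $\|J\tilde f-\tilde f\|_1\lesssim\epsilon f^\sharp(o)$. This proves the second bound. The third follows from $S^*u(o)=\chi(P)u(o)+O(\epsilon)\|u\|_0$. ∎

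**Lemma 6.** Suppose a configuration is good both with and without its point $x_i=o$. Let $\partial$ denote the value with this point minus the value without it. Put $\tilde f=g_z(P)f$ and $\check f=(\chi\tau_z)(P)f$. Then
$$Nh\,(f',\partial T\,f)=4(1-\lambda)p^{1-2\lambda}\big[h^2\nabla\tilde f\cdot\nabla\tilde f'-z\tilde f\tilde f'-\check f\tilde f'-\tilde f\check f'\big]+\tilde O(\epsilon)f^\sharp f'^\sharp,$$
with the right side evaluated at $o$.

*Proof.* A minus sign marks the configuration without $x_i$. Let $u=Q^{-1}Sf$ and $u'=Q_-^{-1}S_-f'$. Extend $u'$ to $i$ by its value at a nearest vertex. Set
$$\mathcal B(u,u')=\sum_{j,k}w_{jk}\Big[\frac{h^2}{c_2r^2}(u_j-u_k)(u'_j-u'_k)-zu_ju_j'\Big].$$
The equations for $u$ and $u'$ say that $\mathcal B(u,u')=(hTf,S^*u')$ and $\mathcal B_-(u,u')=(hT_-f',S_-^*u)$. Insert $S^*u'=F_-f'+\partial S^*u'$ and $S_-^*u=Ff-\partial S^*u$, and subtract. Since $F$ and $F_-$ are symmetric for $(\cdot,\cdot)$, we get the exact identity
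$$\tfrac h2(f',\partial T\,f)=\partial\mathcal B(u,u')-(hTf,\partial S^*u')-(hT_-f',\partial S^*u).\tag{7}$$

Only weights within distance $O(r)$ of $o$ change. We have $\partial q_j=k_r(x_j,o)/N$, so for $j,k\ne i$,
$$\partial w_{jk}=-\lambda w_{jk}\frac{k_r(x_j,o)+k_r(x_k,o)}{Np(o)}(1+O(\epsilon)).$$
These changes sum to $(-2\lambda p^{1-2\lambda}+O(\epsilon))/N$. The new edges contribute $(2p^{1-2\lambda}+O(\epsilon))/N$. The same computation applies to second moments. With $c_o=2(1-\lambda)p(o)^{1-2\lambda}$, in normal coordinates,
$$N\sum|\partial w_{jk}|\lesssim1,\qquad N\sum\partial w_{jk}=c_o+O(\epsilon),\qquad N\sum\partial w_{jk}\frac{(x_j-x_k)^{\otimes2}}{c_2r^2}=c_o\mathrm{Id}+O(\epsilon).$$

On the edges involved, Lemma 5 gives, up to $\tilde O(\epsilon)f^\sharp(o)$,
$$u_j=\tilde f(o),\qquad\tfrac hr(u_j-u_k)=h\nabla\tilde f(o)\cdot\frac{x_j-x_k}r,\qquad\chi(P)hTf(x_j)=\check f(o).$$
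The same holds for $u'$ and $T_-f'$. Finally, $(hTf,\partial S^*u')=\sum_j\partial m_j\,u_j'\,\chi(P)hTf(x_j)$, and similarly for the last term of (7). Substituting into (7) proves the lemma. ∎

## 4. The mean is pseudodifferential

From now on $\eta\ge1$ is fixed, and $N$ is large depending on $\eta$. Let $s_0>0$ be a small constant.

**Lemma 7.** For real $|s|\le s_0$ and $z=(1+s+ih\eta)^2$,
$$D_s:=h\,\mathbb ET-\tau_z(P)=\operatorname{Op}(d_s)+O(h\mathfrak n).$$
Here $d_s$ is real and supported in a fixed compact set. It is negligible, together with each of its derivatives in $(x,\xi,s)$.

*Proof.* For every configuration, $q_i\ge\kappa(0)/(Nr^n)$ and $\|Q^{-1}\|\le1/\operatorname{Im}z$. So $F$ is a smooth function on $M^N$, and each of its derivatives is bounded by a power of $N$.

We use two kinds of derivations on operators between the spaces $\mathcal H$ and $\mathbb C^N$.

- For a smooth function $\vartheta$, acting by multiplication on both spaces, put $\delta_\vartheta C=h^{-1}[\vartheta,C]$.
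- For a smooth vector field $v$ with $\operatorname{div}(pv)=0$, put $\delta_vC=\mathcal VC+[v,C]$. Here $\mathcal V=\sum_iv(x_i)\cdot\nabla_{x_i}$, and $v$ acts as zero on $\mathbb C^N$.

The flow of $v$ preserves the law of the sample, so $\mathbb E\,\mathcal VC=0$. Consequently, for any product $\delta^\alpha$ of such derivations, $\mathbb E\,\delta^\alpha F$ is the corresponding iterated commutator of $\mathbb EF$ with the operators $\vartheta/h$ and $v$.

We claim that $\|\delta^\alpha\partial_s^jF\|\lessapprox1$ on $\mathcal E_N$. Let $J^t$ be the transpose of $J$ for counting measure, and let $\mathbf K=\mathbf mP_N$. Then
$$F=\chi(P)J^t\mathbf m\,\mathbf Q^{-1}\mathbf mJ\chi(P),\qquad\mathbf Q=\mathbf K-z\mathbf m+2\mathbf mJ\chi(P)^2J^t\mathbf m .$$
We examine the factors in turn.

First, $\delta_v(JC)=J[v,C]$ and $\delta_\vartheta(JC)=Jh^{-1}[\vartheta,C]$. So the derivations preserve $J\Psi_c$. They also preserve $\Psi_cJ^t$, because $v+v^t$ is a multiplication operator.

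Second, iterated $\mathcal V$-derivatives of $x_i-x_j$ and of $\vartheta(x_i)-\vartheta(x_j)$ are $O(|x_i-x_j|)$. Hence those of $q_i$, $m_i$ and $w_{ij}$ are $O(1)$, $O(1/N)$ and $O(N^{-2}r^{-n})1_{|x_i-x_j|\le r}$ respectively.

Third, $\|\delta^\alpha\mathbf K\,u\|_{-1}\lesssim\|u\|_1$. To see this, count the factors $\delta_\vartheta$ in $\delta^\alpha$.

- With none, $\delta^\alpha\mathbf K$ is a Laplacian matrix with differentiated weights.
- With one, it is antisymmetric with entries $O(\frac hrN^{-2}r^{-n})$, and we use $u_j\phi_i-u_i\phi_j=(u_j-u_i)\phi_i+u_i(\phi_i-\phi_j)$.
- With two or more, its entries are $O(N^{-2}r^{-n})$.

So every derivative of $\mathbf Q$ is bounded from $\|\cdot\|_1$ to $\|\cdot\|_{-1}$. Leibniz's rule and Lemma 5 give $|\delta^\alpha\partial_s^jFf|(o)\lessapprox f^\sharp(o)$, which proves the claim.

Choose charts in which $\mu$ is Lebesgue measure. Since $n\ge2$, the coordinate fields agree locally with globally defined admissible fields. For example, $\partial_1$ agrees near the origin with $\partial_2(\vartheta y_2)\partial_1-\partial_1(\vartheta y_2)\partial_2$, where $\vartheta$ is a cutoff. Beals's theorem [Z, Chapter 8] now shows that $D_s$ is pseudodifferential, and that each derivative of its local symbols is $\tilde O(1)$. The factors $\chi(P)$ make it compactly microlocalized.

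By Lemma 5, $\|D_s\|$ is negligible. Testing on Gaussian wave packets bounds the local symbols by $C\|D_s\|+\tilde O(h^{1/2})$. The interpolation inequality $\|d\|_{C^j}^2\lesssim\|d\|_{C^0}\|d\|_{C^{2j}}$ then makes every derivative negligible.

Finally, on $\mathcal E_N$ the operator $hT-\tau_z(P)$ is holomorphic in $|z-1|<\frac12$, self-adjoint for real $z$, and of size $\tilde O(\epsilon)$. Cauchy's estimate gives $\operatorname{Im}D_s=O(h\mathfrak n)$. So we may take $d_s$ to be the real part of a principal symbol. ∎

Let $\theta$ be smooth and nondecreasing, constant for large $y$, and equal to $\sqrt y-1$ for $|y-1|\le\frac12$. We also write $\theta$ for the symbol $\theta(|\xi|^2)$. For small complex $s$ we can factor
$$\tau_{(1+s)^2}(y)=\mathsf b(y,s)(\theta(y)-s),$$
where $\mathsf b$ is smooth, $\mathsf b(\cdot,0)>0$ and $\mathsf b(1,0)=1$. Put $B=\mathsf b(P,0)^{-1/2}\in\Psi$.

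**Lemma 8.** There are real compactly supported symbols $\bar d$ and $c_s$, negligible with all derivatives, such that the following holds. Put
$$H_0=h^{-1}(\theta(P)+\operatorname{Op}(\bar d)).$$
For $\zeta=E+i\eta$, $s=hE\in[-s_0/8,s_0/8]$ and $z=(1+h\zeta)^2$,
$$\mathbb ET=(\mathsf b(P,h\zeta)+\operatorname{Op}(c_s))(H_0-\zeta)+O(\mathfrak n).$$

*Proof.* Where $|\theta|\le s_0/2$, the implicit function theorem gives a solution $s=\theta+\bar d$ of $\mathsf b\,(\theta-s)+d_s=0$, with $\bar d$ negligible in every $C^j$. Cut $\bar d$ off, leaving it unchanged on $|\theta|\le s_0/4$. Define
$$c_s=\frac{d_s-\mathsf b\bar d}{\theta+\bar d-s}.$$
The numerator vanishes where the denominator does, so Taylor's formula in $s$ shows that $c_s$ is smooth and negligible.

Now quantize $d_s=\mathsf b\bar d+c_s(\theta+\bar d-s)$. Each product has a negligible factor, so the composition errors are $O(h\mathfrak n)$. So is the cost of replacing $s$ by $h\zeta$ in the other factor. Add $\tau_z(P)$ and apply Lemma 7. ∎

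## 5. The effective Hamiltonian

Normalize $\|\psi\|=1$. Direct differentiation gives $\|(P-1)^k\psi\|\lesssim h^{k/2}$. Hence $J\psi=S\psi+O(h^\infty)$, and we may take $S\psi$ as the initial vector. Also $\psi':=B\psi=\psi+O(h^{1/2})$.

On $\mathcal E_N$, take $z=1$ in (2) and Lemma 5. The vector $2Q^{-1}S\psi$ is negligibly close to $S\psi$, and $P_N-1$ maps it to a negligible vector. We can therefore fix a negligible $\delta\ge h^{1/2}$ such that, on $\mathcal E_N$,
$$\|\theta(P_N)S\psi\|+\|hH_0\psi'\|\le\delta^2.\tag{8}$$

From now on $E\in I:=[-\delta/h,\delta/h]$, $\zeta=E+i\eta$ and $z=(1+h\zeta)^2$. All bounds are uniform in $E\in I$. Put
$$R_0=(H_0-\zeta)^{-1},\qquad\Lambda=|H_0-E|+\log^4N,$$
$$\|C\|_\Lambda=\|\Lambda^{1/2}C\Lambda^{1/2}\|,\qquad\widehat C=\Lambda^{-1/2}C\Lambda^{-1/2}.$$
For unit vectors $f$,
$$h^{n-1}\|(R_0f)^\sharp\|_{L^\infty}^2\lesssim\frac1\eta,\qquad h^{n-1}\|(\Lambda^{-\frac12}f)^\sharp\|_{L^\infty}^2\lesssim\log N,\qquad h^{n-1}\|(\Lambda^{-\frac12}f)^\sharp\|_{L^4}^4\lessapprox h^{\frac12}.\tag{9}$$
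To prove this, split the spectrum of $H_0$ in $|hH_0|\le c$ into unit intervals. Apply the quasimode bounds on each, and sum by Cauchy–Schwarz. On the rest of the spectrum $R_0$ and $\Lambda^{-1}$ are $O(h)$, and (1) suffices. The first bound also holds with $\eta$ replaced by $1$.

Define
$$\Phi_0=2g_1(P)B,\qquad\Phi_1=2(\chi\tau_1)(P)B,\qquad\Phi f=(\Phi_0f,\Phi_1f,h\nabla\Phi_0f),$$
and let $\Phi(x)f=(\Phi f)(x)\in\mathbb C^{2+d}$. From here on, $\phi$ denotes the principal symbol of $\Phi$. On $S^*M$ it equals $(1,0,i\xi)$. Set
$$\sigma=(1-\lambda)\frac\rho p\begin{pmatrix}-1&-1&0\\-1&0&0\\0&0&\mathrm{Id}\end{pmatrix},\qquad Z(x)=\frac1{Nh}\Phi(x)^*\sigma(x)\Phi(x).$$
Then $Z$ is the main term of Lemma 6 at $z=1$, multiplied by $B$ on both sides. For $\xi,\xi'\in S_x^*M$,
$$\phi(x,\xi)^*\sigma(x)\phi(x,\xi')=(1-\lambda)\frac\rho p\,(\xi\cdot\xi'-1).\tag{10}$$
Fix a real $a\in C^\infty(M)$ and put
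$$Y_i=Z(x_i)-\mathbb EZ,\qquad V=\sum_iY_i,\qquad R=(H_0+V-\zeta)^{-1},$$
$$A=\Phi_0a\Phi_0,\qquad K=R^*AR .$$
In the setting of Theorem 3 we have $\sigma=0$, so every estimate on $Y_i$ or $V$ below is trivial. Otherwise $\beta_N$ is bounded.

**Lemma 9.** Let $\Xi$ be a random operator of norm at most $N^C$. Suppose that $\Xi-\mathbb E\Xi$ and its adjoint take values in the spectral subspace of $P$ for $\operatorname{supp}\chi$. Suppose also that on $\mathcal E_N$, moving any $x_i$ to any $y$ changes $\langle f',\Xi f\rangle$ by at most
$$\frac\alpha{Nh}\big((f^\sharp f'^\sharp)(x_i)+(f^\sharp f'^\sharp)(y)\big).$$
Then w.o.p. $\|\widehat\Xi-\mathbb E\widehat\Xi\|\lesssim\alpha(\beta_N/\log N)^{1/2}+N^{-1}$.

*Proof.* Treat the real and imaginary parts separately. They are matrices of size $O(h^{-n})$. On $\mathcal E_N$, by (9), the variance proxy of $\widehat\Xi$ satisfies
$$\langle f,\mathbf Vf\rangle\lesssim\frac{\alpha^2h^{1-n}\log N}{N^2h^2}\cdot N\|\Lambda^{-1/2}f\|^2\lesssim\frac{\alpha^2\beta_N}{\log^3N}\|f\|^2.$$
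Apply the matrix Efron–Stein inequality with $k=\lceil\log^2N\rceil$, and then Markov's inequality. The event $\mathcal E_N^c$ contributes at most $N^{Ck}e^{-c\log^4N}$ to the moment. ∎

**Proposition 10.** Let $H_N=h^{-1}(\sqrt{P_N}-1)$ and $v_E=(H_N-\zeta)^{-1}S\psi$. For each $E\in I$, w.o.p.,
$$\|R\|_\Lambda\lessapprox1,\qquad\big|\langle v_E,av_E\rangle-\langle\psi',K\psi'\rangle\big|\le\mathfrak n\|\Lambda^{-1/2}\psi'\|^2 .$$

*Proof.* Lemma 9 gives $\|\widehat V\|=o(1)$ w.o.p. Let $\zeta_1=E+i\log^4N$ and $R_1=(H_0+V-\zeta_1)^{-1}$. A Neumann series gives $\|R_1\|_\Lambda\lesssim1$. The first claim follows from $\|R\|\le1/\eta$ and
$$R=R_1+(\zeta-\zeta_1)R_1^2+(\zeta-\zeta_1)^2R_1RR_1.$$

Both $h\zeta$ and $[B,H_0]$ are negligible. So Lemma 8 gives
$$B(\mathbb ET)B=(1+C)(H_0-\zeta)+O(\mathfrak n),$$
where $C\in\Psi$ has negligible seminorms. Then $C$ and $[H_0,C]$ are negligible, hence so is $\Lambda^{-1}C\Lambda$. By interpolation, so is $\Lambda^{-1/2}C\Lambda^{1/2}$.

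By Lemma 6, we may apply Lemma 9 to $\Xi=BTB-\sum_iZ(x_i)$ with $\alpha\lessapprox\epsilon+|1-\lambda|\delta$. Under the hypotheses of either theorem, $\alpha^2\beta_N$ is negligible. Therefore, w.o.p.,
$$BTB=H_0+V-\zeta+W,\qquad\|\widehat W\|\le\mathfrak n,$$
and so $\|(BTB)^{-1}-R\|_\Lambda\le\mathfrak n$.

Partial fractions give $(H_N-\zeta)^{-1}=2(1+h\zeta)h(P_N-z)^{-1}+O(h)$. By (2) and Lemma 5,
$$v_E=2(1+h\zeta)Q^{-1}SB\,(BTB)^{-1}\psi'+O(h)=J\Phi_0R\psi'+O(\mathfrak n)\|\Lambda^{-1/2}\psi'\|.$$
Here we used $\|\Lambda^{-1/2}\psi'\|\gtrsim h^{1/2}$ to absorb the $O(h)$ term. Conclude by (6). ∎

## 6. The kinetic limit

For an operator $C$ define
$$\mathcal D(C)(x)=h^{n-1}\Phi(x)C\Phi(x)^*,\qquad\mathcal S(C)=N\!\int ZCZ\,d\mu=\beta_N\,\Phi^*\,\frac p\rho\,\sigma\mathcal D(C)\sigma\,\Phi .$$
Then $\|\mathcal S(C)\|\lesssim\sup_x|\mathcal D(C)(x)|$. When $\|\Sigma\|\le\eta/2$, put $G_\Sigma=(H_0-\zeta-\Sigma)^{-1}$. A Neumann series gives $\|G_\Sigma\|_\Lambda\lessapprox1$. We write $\bar R=\mathbb ER$ and $\bar K=\mathbb EK$.

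### 6.1 Self-consistent equations

**Lemma 11.** For $C\in\{R,K\}$,
$$\operatorname{Var}\langle f',Cf\rangle\lessapprox h^{1/2}\|\Lambda^{-1/2}f\|^2\|\Lambda^{-1/2}f'\|^2.\tag{11}$$
If $\Sigma':=\mathcal S(\bar R)$ has norm at most $\eta/2$, then $G':=G_{\Sigma'}$ satisfies
$$\|\bar R-G'\|_\Lambda+\|\bar K-G'^*(A+\mathcal S(\bar K))G'\|_\Lambda\lessapprox h^{1/4}.\tag{12}$$
Both statements hold uniformly when $\sigma$ is replaced by $s\sigma$ with $0\le s\le1$.

*Proof.* By (9) and Hölder's inequality, for unit vectors $f,f'$ independent of $x_i$,
$$\|\widehat Y_i\|\lessapprox h,\qquad N\,\mathbb E\|\widehat Y_if\|^2\lessapprox1,\qquad N\,\mathbb E|\langle f',\widehat Y_if\rangle|^2\lessapprox h^{1/2}.\tag{13}$$
Let a superscript $(i)$ mean that $Y_i$ has been removed from $V$. The proof of $\|R\|_\Lambda\lessapprox1$ applies equally to $R^{(i)}$ and to $sV$. The resolvent identity gives
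$$R-R^{(i)}=-R^{(i)}Y_iR^{(i)}+\cdots,\qquad K-K^{(i)}=-R^{(i)*}Y_iK^{(i)}-K^{(i)}Y_iR^{(i)}+\cdots.$$
The dots stand for at most three terms $C_1Y_iC_2Y_iC_3$. In each, $C_1$ and $C_3$ are independent of $x_i$, and all $\|C_j\|_\Lambda\lessapprox1$ w.o.p.

The scalar Efron–Stein inequality bounds the variance by $\sum_i\mathbb E|\langle f',(C-C^{(i)})f\rangle|^2$. By (13), the linear terms contribute $\tilde O(h^{1/2})$ and the others $\tilde O(h^2)$, relative to the norms in (11). This proves (11).

Next, $\mathbb E[CV]=N\,\mathbb E[(C-C^{(1)})Y_1]$. We measure errors in this expression by the norm $\|\Lambda^{1/2}\cdot\Lambda^{-1/2}\|$. By (13), the dotted terms contribute $\tilde O(h)$. Replacing $Y_1$ by $Z(x_1)$ in the other terms costs $\tilde O(N\|\mathbb EZ\|^2)=\tilde O(h^{n-1})$.

What remains are terms $-\mathbb E[C_1\mathcal S(C^{(1)})]$ with $C\in\{R,K\}$. By (9) and (11), $\mathcal D(C^{(1)}-\mathbb EC)(x)$ has root mean square $\tilde O(h^{1/4})$, uniformly in $x$. For deterministic $f$ and random $f'$, Cauchy–Schwarz in the sample and then in $x$ gives
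$$\mathbb E|\langle f',\mathcal S(C^{(1)}-\mathbb EC)f\rangle|\lessapprox h^{1/4}(\mathbb E\|f'\|^2)^{1/2}\|f\|.$$
Thus, up to $\tilde O(h^{1/4})$,
$$\mathbb E[RV]=-\bar R\Sigma',\qquad\mathbb E[KV]=-\bar R^*\mathcal S(\bar K)-\bar K\Sigma'.$$
Take expectations in $R(H_0+V-\zeta)=1$ and in $K(H_0+V-\zeta)=R^*A$. Multiplying on the right by $G'$ gives (12). ∎

### 6.2 The Green's function on the diagonal

**Lemma 12.** Let $X,\Sigma\in\Psi$, and suppose that $X$ has an $h$-independent principal symbol $b$. Let $\ell<\ell_*$. For all large $\eta$, uniformly in $x\in M$ and $E\in I$,
$$\mathcal D(XG_\Sigma)(x)=\mathfrak g_b(x)+o(1)+O(e^{-\eta\ell}),\qquad\mathfrak g_b(x):=\frac1{(2\pi)^n\rho(x)}\int_{T_x^*M}\frac{b\,\phi\phi^*}{\theta-i0}\,d\xi .$$
The implied constant depends on $\ell$ and on seminorms of $X$ and $\Sigma$, but not on $\eta$.

*Proof.* Write $H=H_0-E$. Let $\Pi=\chi_1(hH_0)$, where $\chi_1$ is a cutoff with small support that equals $1$ near $0$.

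*Away from $S^*M$.* We have $G_\Sigma(1-\Pi)=(1+G_\Sigma\Sigma)R_0(1-\Pi)$ and $R_0(1-\Pi)\in h\Psi$. By the symbolic calculus, the first summand yields the part of $\mathfrak g_b$ cut out by $1-\chi_1(\theta)$.

Since $(H+i)XG_\Sigma$ is bounded, (9) gives $\|\Phi(x)XG_\Sigma\|\lesssim h^{-(n-1)/2}$. Also $\|\Phi(x)\|\lesssim h^{-n/2}$. So the second summand contributes $O(h^{1/2})$.

*Near $S^*M$.* Write
$$XG_\Sigma\Pi=i\int_0^\infty C(t)e^{-itH}dt,\qquad C(t)=e^{-\eta t}XU(t)\Pi,\qquad U(t)=e^{-it(H_0-\Sigma)}e^{itH_0}.$$
We have $U'=iUe^{-itH_0}\Sigma e^{itH_0}$. So $U(t)\in\Psi$ for bounded $t$, by Egorov's theorem. Gronwall's inequality gives $\partial_t^j\operatorname{ad}_{H_0}^kU=O(e^{ct})$ for all $t\geq0$.

Fix $\ell'\in(\ell,\ell_*)$. Split the integral smoothly into three parts: small $t$, the range $t\ge\ell'$, and a compact subset of $(0,\ell_*)$.

*Small times.* The parametrix gives
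$$\mathcal D(C(t)e^{-itH_0})(x)=\frac1{(2\pi)^n\rho\, h}\int e^{-it\Theta(t,x,\xi)/h}c(t,x,\xi)\,d\xi+O(h^\infty).$$
Here $\Theta(0)=\theta+\bar d$, $\ |\partial_\xi\Theta|\gtrsim1$, and $c(0)\to b\chi_1(\theta)\phi\phi^*$. Integration by parts in $\xi$ bounds this by $O(h^{-1}(1+|t|/h)^{-2})$. Substitute $t=ht'$, and use $hE\to0$ and dominated convergence. Since $i\int_0^\infty e^{-it'\theta}dt'=(\theta-i0)^{-1}$, we obtain the rest of $\mathfrak g_b$.

The same computation gives a bound needed below. For a real symbol $\vartheta$ supported near $S^*M$,
$$h^{n-1}\|(H+i)^{-1}\operatorname{Op}(\vartheta)\Phi(x)^*\|^2\lesssim\int_{S_x^*M}\vartheta^2+o(1).\tag{14}$$
Indeed, $(1+y^2)^{-1}$ is majorized by a multiple of the Fourier transform of $e^{-|t|}\chi_2(t)$, where $\chi_2$ is a positive definite bump function with small support.

*Large times.* Let $\mathcal I=\int\tilde C(t)e^{-itH}dt$ be either of the two remaining parts. Integration by parts in $t$ gives
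$$\|(H+i)\mathcal I(H+i)\|\lesssim\sum_{j\le2,\,k\le1}\int\|\partial_t^j\operatorname{ad}_{H_0}^k\tilde C\|\,dt.\tag{15}$$
By (9), the part with $t\geq\ell'$ contributes $O(\eta^2e^{-\eta\ell'})=O(e^{-\eta\ell})$.

*Intermediate times.* We use the argument of [SZ]. It suffices to let $x$ tend to a point $x_*$ as $N\to\infty$. The directions at $x_*$ that return to $x_*$ at a time in $\operatorname{supp}\tilde C$ form a compact null set. Choose $\vartheta$ equal to $1$ near the corresponding rays over $\operatorname{supp}\chi_1(\theta)$, with $\int_{S^*_{x_*}M}\vartheta^2$ arbitrarily small.

The Hamiltonian flow of $\theta+\bar d$ converges to the geodesic flow there. So Egorov's theorem gives $\mathcal D(\mathcal I(1-\operatorname{Op}(\vartheta)))(x)=O(h^\infty)$. By (9), (14) and (15), $\mathcal D(\mathcal I\operatorname{Op}(\vartheta))(x)$ is arbitrarily small. This part is therefore $o(1)$. ∎

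### 6.3 Solving the equations

Fix $\ell<\ell_*$. If $\lambda=1$ or $\beta=0$, allow any $\ell<\infty$, and read $\Sigma=\mathcal C=0$ below. Let $\Delta$ denote any quantity bounded by $o(1)+Ce^{-\eta\ell}$. For the rest of the paper, constants $C$ are independent of $\eta$.

Define
$$b=\int_0^\ell e^{-2\eta t}e^{t\mathcal G}a\,dt,\qquad\text{so that}\qquad(2\eta-\mathcal G)b=a+O(e^{-2\eta\ell}).\tag{16}$$
The function $b$ is bounded in $C^\infty(S^*M)$ uniformly in $\eta$. Extend it homogeneously of degree zero, and cut it off near $S^*M$. Put
$$X=\operatorname{Op}(b),\qquad\Sigma=\beta\,\Phi^*\frac p\rho\sigma\mathfrak g_1\sigma\Phi,\qquad G=G_\Sigma,\qquad K_0=i(G^*X-XG).$$

Since $\operatorname{Im}(\theta-i0)^{-1}=\pi\delta_0(\theta)$, formula (10) gives, on $S^*M$,
$$\beta\frac p\rho\,\phi^*\sigma(2\operatorname{Im}\mathfrak g_b)\sigma\phi=\mathcal Cb .$$
In particular, the principal symbol of $2\operatorname{Im}\Sigma$ equals $\gamma$ on $S^*M$. Lemma 12 now yields
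$$\|\mathcal S(R_0)\|\le C,\qquad\mathcal S(G)=\Sigma+O(\Delta),\qquad\mathcal S(K_0)=\operatorname{Op}(b_1)+O(\Delta),\tag{17}$$
where $b_1=\mathcal Cb$ on $S^*M$. If $\lambda=1$ or $\beta=0$, the prefactor in $\mathcal S$ tends to zero. Lemma 12 with any one admissible length then makes all three operators $o(1)$, so (17) holds for every $\ell$.

Introduce
$$\Omega=(R_0^*R_0+h^{1/10}\Lambda^{-1})^{1/2},\qquad\|Y\|_\Omega=\|\Omega^{-1}Y\Omega^{-1}\|.$$

**Proposition 13.** For all large $\eta$, $\ \|\bar K-K_0\|_\Omega\le\Delta$.

*Proof.* By (9) and Neumann series, for any $Y$ and any $\|\Sigma_1\|\le\eta/2$,
$$\|\mathcal S(Y)\|\le\frac C\eta\|Y\|_\Omega,\qquad\|G_{\Sigma_1}\Omega^{-1}\|\le2,\qquad\|\Omega^{-1}G_{\Sigma_1}\|\le2.\tag{18}$$
Also $\|Y\|_\Omega\le h^{-1/10}\|Y\|_\Lambda$, so the errors in (12) are $o(1)$ in $\|\cdot\|_\Omega$.

Suppose that $\|\Sigma'\|\le\eta/2$. Then $\|G'-R_0\|_\Omega=\|R_0\Sigma'G'\|_\Omega\le\eta$. By (12), (17) and (18), this implies $\|\Sigma'\|\le C$. The same implication holds with $s\sigma$ in place of $\sigma$. The operator $\Sigma'$ is continuous in $s\in[0,1]$ and vanishes at $s=0$. So for $\eta>2C$ we have $\|\Sigma'\|\le C$ unconditionally, and (12) applies.

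Since $G'-G=G'(\Sigma'-\Sigma)G$, we get
$$\|\Sigma'-\Sigma\|\le\frac C\eta\|\Sigma'-\Sigma\|+\Delta.$$
Hence $\|\Sigma'-\Sigma\|\le\Delta$. Likewise (12) and (18) give $\|\bar K\|_\Omega\le C$. We may therefore replace $G'$ by $G$:
$$\|\bar K-G^*(A+\mathcal S(\bar K))G\|_\Omega\le\Delta.\tag{19}$$

We show that $K_0$ satisfies the same inequality. Algebraically,
$$K_0=G^*YG,\qquad Y=2\eta X-i[H_0,X]+i(\Sigma^*X-X\Sigma).$$
Up to $o(1)$, the symbol of $Y$ on $S^*M$ is $(2\eta-\mathsf H+\gamma)b$. By (16), this equals $a+\mathcal Cb+O(e^{-2\eta\ell})$. Using (17) and dividing by $\theta$, we find
$$Y-A-\mathcal S(K_0)=\operatorname{Op}(b_2)\theta(P)+O(\Delta)$$
for a smooth compactly supported symbol $b_2$.

Now $\theta(P)G=h+(h\zeta+h\Sigma-\operatorname{Op}(\bar d))G$ and $\|h\Omega^{-1}\|=o(1)$. So $\|\theta(P)G\Omega^{-1}\|=o(1)$, and (19) holds for $K_0$.

Subtracting the two inequalities and using (18) gives $\|\bar K-K_0\|_\Omega\le\frac C\eta\|\bar K-K_0\|_\Omega+\Delta$. ∎

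## 7. Proof of Theorems 1 and 3

It suffices to treat real $a\in C^\infty(M)$ and to work on $\mathcal E_N$, where $\|S\psi\|\to1$. Put
$$\alpha_N(t)=\langle e^{-itH_N}S\psi,\,a\,e^{-itH_N}S\psi\rangle.$$
Then $\alpha_N(t)=\int a\,d\nu_t^N+o(1)$, uniformly in $t$.

**The Laplace transform.** By Plancherel's theorem,
$$\int_0^\infty e^{-2\eta t}\alpha_N(t)\,dt=\frac1{2\pi}\int_{\mathbb R}\langle v_E,av_E\rangle\,dE .$$
By (8) and the spectral theorem, the integrals of $\|v_E\|^2$ and $\|R_0\psi'\|^2$ over $\mathbb R\setminus I$ tend to zero. The spectral theorem also gives
$$\int_I\|\Lambda^{-1/2}\psi'\|^2dE\lesssim\log N,\qquad\int_I\|\Omega\psi'\|^2dE\le C.$$

On $I$ we make three replacements. Proposition 10 replaces $\langle v_E,av_E\rangle$ by $\langle\psi',K\psi'\rangle$. Then (11) replaces $K$ by $\bar K$. The integrated errors of these two steps tend to zero in mean. Finally, Proposition 13 replaces $\bar K$ by $K_0$, with deterministic error $\Delta$.

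Since $K_0=G^*YG$ with $Y$ bounded, we may extend the integral back to $\mathbb R$ at cost $o(1)$. The operator $\Sigma$ does not depend on $E$, so contour integration gives $\text{p.v.}\int G\,dE=i\pi$. Hence
$$\frac1{2\pi}\int_{\mathbb R}\langle\psi',K_0\psi'\rangle\,dE=\langle\psi',X\psi'\rangle\to b(x_0,\xi_0).$$
So for each large $\eta$, with probability tending to one,
$$\Big|\int_0^\infty e^{-2\eta t}\big(\alpha_N(t)-e^{t\mathcal G}a(x_0,\xi_0)\big)\,dt\Big|\le Ce^{-\eta\ell}.\tag{20}$$

**Tightness.** Symmetrizing over edges and applying Cauchy–Schwarz gives
$$|\langle v,[P_N,a]u\rangle|\lesssim h\|(P_N+1)^{1/2}u\|\,\|(P_N+1)^{1/2}v\|.$$
So $[(P_N+1)^{-1},a]=O(h)$. Since $\theta(P_N)$ is a smooth function of $(P_N+1)^{-1}$, Fourier inversion gives $[\theta(P_N),a]=O(h)$.

By (8), replacing $H_N$ by $\theta(P_N)/h$ changes $\alpha_N$ by $o(1)$, uniformly in $t$. The resulting functions are uniformly bounded and uniformly Lipschitz. Thus $\alpha_N$ is tight for locally uniform convergence.

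**The limit.** Let $\alpha$ be any limit in law, and put $f(t)=\alpha(t)-e^{t\mathcal G}a(x_0,\xi_0)$. Almost surely, (20) holds for $\alpha$ and all large rational $\eta$. Consider the entire function of exponential type
$$w\mapsto\int_0^{\ell/2}e^{w(\ell/2-t)}f(t)\,dt.$$
It is bounded on the closed left half-plane. By (20) and the boundedness of $f$, it is also bounded on the positive real axis. The Phragmén–Lindelöf principle, applied in the two right quadrants, shows that it is bounded everywhere. It is therefore constant, and it tends to zero as $w\to-\infty$. So $f=0$ on $[0,\ell/2]$.

Let $\ell\uparrow\ell_*$, or $\ell\to\infty$ if $\lambda=1$ or $\beta=0$. Every limit then equals the deterministic function $e^{t\mathcal G}a(x_0,\xi_0)$ on $[0,t_1]$, which gives uniform convergence in probability.

For the last sentence of Theorem 3, the stated bandwidth gives $\epsilon\lessapprox(Nh^n)^{-1/(2n+2)}$. Hence
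$$\epsilon^2\beta_N\lessapprox h^{-1}(Nh^n)^{-(n+2)/(n+1)},$$
which is at most a positive power of $h$ in the stated range. ∎
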